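\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\def\C{{\bf C}}\def\R{{\bf R}}\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\P{{\bf P}}
\def\cI{\mathscr{I}}\def\cJ{\mathscr{J}}\def\cM{\mathscr{M}}\def\cN{\mathscr{N}}
\def\cO{\mathscr{O}}\def\cR{\mathscr{R}}\def\cU{\mathscr{U}}\def\cV{\mathscr{V}}
\def\cH{\mathscr{H}}\def\cW{\mathscr{W}}
\def\tW{\widetilde W}\def\bY{\overline Y}\def\hS{\widehat\Sigma}
\def\KK{\mathrm{K3}^{[2]}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\LG}{LG}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}

\begin{document}
\title[Embeddings of hyperk\"ahler fourfolds]{On the projective embeddings of polarized hyperk\"ahler fourfolds}
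\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which periods of polarized hyperk\"ahler fourfolds of $\KK$-type correspond to very ample polarizations.

Our main result is an analogue of Saint-Donat's theorem on K3 surfaces. In degree at least $32$, the polarization is very ample and projectively normal at every point of the moduli space outside an explicit finite list of Heegner divisors. In degree at least $2000$, the divisors along which it is not very ample are exactly those defined by an isotropic class of degree $1$ or $2$.

We also give explicit bounds for syzygies and for Seshadri constants at all points. They all come from the ample cone of an O'Grady tenfold attached to the fourfold.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective hyperk\"ahler fourfold of $\KK$-type and let $L$ be a polarization on $X$, that is, a primitive ample class. The \emph{degree} of $L$ is its square $L^2=2n$ for the Beauville--Bogomolov--Fujiki form. For each degree $2n$ and each divisibility $\gamma\in\{1,2\}$ that occurs, the pairs $(X,L)$ form a $20$-dimensional moduli space $\cM_{2n}^{(\gamma)}$. Debarre and Macr\`i found the image of its period map by listing the Heegner divisors along which the class $L$ cannot be ample (\cite[Theorem~6.1]{DM}).

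One would next like to read off from the period whether $L$ is \emph{very} ample. For K3 surfaces, this is Saint-Donat's theorem: a polarization of degree at least $4$ is very ample unless it has product $1$ or $2$ with an isotropic divisor class (\cite{SD}). For fourfolds, very ampleness has been studied for general members of the moduli spaces (\cite{De,Pi}), for the few families with a projective construction, and for tautological classes on Hilbert squares (\cite{CG,Kn}). Fixed divisors are understood on all fourfolds (\cite{Ri,AH}). Outside those particular families, these results do not tell whether a given pair $(X,L)$ is embedded by $|L|$, even when $X$ has Picard number~$1$.

Our main result (Theorem~\ref{main}) has two parts. When $2n\ge32$, the polarization is very ample and projectively normal at \emph{every} point of $\cM_{2n}^{(\gamma)}$ outside finitely many explicit Heegner divisors. When $2n\ge2000$, Saint-Donat's criterion holds unchanged in codimension $1$: the locus where $L$ is not very ample consists of the divisors where $L$ has product $1$ or $2$ with an isotropic divisor class, together with a subset of codimension at least $2$. Unlike for K3 surfaces, this last subset cannot be omitted (Example~\ref{trig}).

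The key step is an explicit bound for the nef cone of the blow up of $X\times X$ along the diagonal, in terms of the Picard lattice (Theorem~\ref{nef}). This blow up is not symplectic, but a $\P^1$-fibration over it maps onto an exceptional divisor in a hyperk\"ahler \emph{tenfold} of O'Grady's type. We construct the tenfold using the work of Lehn--Sorger (\cite{LS}) and Bakker--Lehn (\cite{BL}), and its ample cone is known by Mongardi--Onorati (\cite{MO}). The model for this argument is the use of Hilbert squares by Gounelas--Ottem to study cotangent bundles of K3 surfaces (\cite{GO}). The passage from the diagonal to projective normality and syzygies follows Hwang--To and Lazarsfeld--Pareschi--Popa, who treated abelian varieties (\cite{HwT,LPP}).

The same bound has other consequences. Every fourfold with Picard number $1$ and degree at least $24$ is projectively normal, and so is $8L$ for every ample $L$ on every $X$ (Corollary~\ref{corpn}). Seshadri constants are bounded below at all points (Corollary~\ref{sesh}). For Picard number $1$ and large degree, our bound for the nef cone is within $6\%$ of the best possible one (Remark~\ref{sharp}).

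We do not obtain a complete classification. The bound $2000$ is surely not optimal, the smallest degrees are not covered, and we do not list the components of codimension at least $2$.

\section{Lattices}\label{seclat}

Let $X$ be a projective hyperk\"ahler fourfold of $\KK$-type. We write $a\cdot b$ and $a^2$ for the Beauville--Bogomolov--Fujiki form and use integrals for intersection numbers on $X$, so that $\int_Xa^4=3(a^2)^2$. Set
$$N_1(X):=H^2(X,\Z)^\vee\cap H^{1,1}(X)\subset\Pic(X)\otimes\Q .$$
It contains $\Pic(X)$ with index at most $2$. Squares of elements of $\Pic(X)$ are even, and squares of the other elements of $N_1(X)$ are in $-\frac12+2\Z$.

A \emph{wall class} is an element $\rho$ of $N_1(X)$ with $\rho^2\in\{-\frac12,-2,-\frac52\}$. By \cite[Theorem~5.1]{DM}, the ample cone of $X$ is one of the chambers cut out in the positive cone by the hyperplanes orthogonal to the wall classes.

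A \emph{weight} of $\rho\in N_1(X)$ is a positive integer $w$ such that
\begin{equation}\label{weight}
w^2-6\rho^2\in\{4,12,16,24\}.
\end{equation}
The values $12$ and $24$ can only occur when $3\mid w$. The classes with $\rho^2\le2$ that have a weight are the following.
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
\rho^2&-\frac52&-2&-\frac12&0&\frac32&2\\ \hline
\text{largest weight }w&3&2&3&4&5&6\\
2w-1&5&3&5&7&9&11
\end{array}
\end{equation}
A non-zero class with a weight is a wall class or has non-negative square, so it has constant sign on the ample cone. Let $\cR_X$ be the set of pairs $(\rho,w)$, where $\rho$ is positive on the ample cone and $w$ is a weight of $\rho$. For an ample class $A\in\Pic(X)\otimes\R$, we define
$$\tau(A):=\min\Bigl\{\sqrt{A^2/6}\ ,\ \inf_{(\rho,w)\in\cR_X}\frac{A\cdot\rho}{w}\Bigr\}.$$
The function $\tau$ is homogeneous of degree $1$ and concave, hence continuous on the ample cone.

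\begin{lemm}\label{num}
Let $L$ be an ample line bundle on $X$.

\noindent{\rm(a)} If $L^2\ge32$ and $\tau(L)<2$, there is a class $\rho$ as in table~\eqref{table} with $0<L\cdot\rho\le2w-1$.

\noindent{\rm(b)} If $\Pic(X)=\Z L$, we have $\tau(L)\ge L^2/\sqrt{6L^2+96}$. If moreover $L^2\ge24$, we have $\tau(L)\ge2$.

\noindent{\rm(c)} We always have $\tau(L)\ge\frac14$, and $\tau(L)\ge\frac13$ unless $L\cdot F=1$ for some isotropic $F\in\Pic(X)$.
\end{lemm}

\begin{proof}
Set $q:=L^2$. For (a), there is a pair $(\rho,w)\in\cR_X$ with $L\cdot\rho\le2w-1$, and the Hodge index theorem gives $32\rho^2\le(2w-1)^2$. Since $6\rho^2\ge w^2-24$, this forces $w\le8$. The pairs $(\rho^2,w)$ with $\rho^2>2$ and $w\le8$ are $(\frac72,5)$, $(4,6)$, $(\frac{11}2,7)$, $(\frac{15}2,7)$, $(8,8)$, and $(10,8)$, and none of them satisfies the inequality.

For (b), let $(\rho,w)\in\cR_X$. We have $\rho=aL$, where $2a$ is a positive integer which is even unless $q\equiv6\pmod8$. The first assertion follows from $w^2\le6a^2q+24$. Assume $q\ge24$ and $aq\le2w-1$. Then $a^2q(q-24)+2aq\le95$, so $(a,q)$ is $(1,24)$ or $(\frac12,30)$. In the first case, $\rho$ has no weight. In the second, $w=7$ and $aq=15>2w-1$.

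For (c), if $\rho^2\le0$, we use $L\cdot\rho\ge1$ and table~\eqref{table}. If $\rho^2=\frac32$, we have $L\cdot\rho\ge2$ and $w=5$. If $\rho^2\ge2$, we have $9(L\cdot\rho)^2\ge18\rho^2\ge6\rho^2+24\ge w^2$.
\end{proof}

The next two lemmas describe the ample cone around a class of large square which has small product with an isotropic class or with a wall class. They are only used in Section~\ref{secmain}.

\begin{lemm}\label{iso}
Let $L$ be an ample line bundle and let $F\in\Pic(X)$ be isotropic, with $k:=L\cdot F>0$. If $L^2>6k+\frac52k^2$, the class $F$ is nef and $L-3F$ is ample.
\end{lemm}

\begin{proof}
The class $L-3F$ is in the positive cone. Let $\rho$ be a wall class with $l:=L\cdot\rho>0$ and set $j:=F\cdot\rho\in\Z$. The orthogonal projection of $\rho$ onto the hyperbolic plane spanned by $L$ and $F$ has square
$$\frac{2jl}{k}-\frac{j^2L^2}{k^2}\ge\rho^2\ge-\frac52 .$$
This excludes $j<0$. If $j>0$, it gives $l\ge j\bigl(\frac{L^2}{2k}-\frac{5k}4\bigr)>3j$.
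\end{proof}

\begin{lemm}\label{wall}
Assume that $X$ has Picard number $2$. Let $L$ be an ample line bundle with $L^2\ge2000$ and let $\rho_0$ be a wall class, primitive in $N_1(X)$, such that $k:=L\cdot\rho_0\in\{1,\dots,5\}$. Set
$$r:=-\rho_0^2\ ,\quad\eta:=-\rho_0/r\ ,\quad N:=L-k\eta\ ,\quad c:=\sqrt{\tfrac1r+\tfrac52}\ ,$$
so that $\eta\cdot\rho_0=1$ and $N\cdot\rho_0=0$. Let $A:=\beta N+a\eta$, where $\beta>0$.

\noindent{\rm(a)} Assume $c|a|\le44\beta$. If $a>0$, the class $A$ is ample. If $a<0$, it is in the chamber adjacent to the ample cone along the ray $\R_{>0}N$.

\noindent{\rm(b)} If $\beta\ge\frac7{10}$ and $7\le a\le8$, the class $A$ is ample and $\tau(A)>2$.
\end{lemm}

Note that $c<2.13$ in all cases and $c<1.71$ when $r=\frac52$.

\begin{proof}
We have $N^2\ge L^2>44^2$. Let $\rho\in N_1(X)$ satisfy $\rho^2\ge-\frac52$ and $N\cdot\rho>0$, and set $m:=N\cdot\rho/\sqrt{N^2}$. Then
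$$\rho^2=m^2-r(\eta\cdot\rho)^2\qquad\text{and}\qquad rm^2=(\rho\cdot\rho_0)^2-\rho^2\rho_0^2 .$$
The last expression is an integer. This is clear if $\rho$ or $\rho_0$ is in $\Pic(X)$; otherwise, it does not change when $\rho$ is replaced with $\rho-\rho_0\in\Pic(X)$. Therefore $rm^2\ge1$, and we obtain, for any weight $w$ of $\rho$,
$$|\eta\cdot\rho|\le cm\ ,\qquad w\le m\sqrt{6+24r}\ ,\qquad A\cdot\rho>(44\beta-c|a|)\,m .$$
The convex cone defined by $c|a|\le44\beta$ is contained in the positive cone and contains $L$. By the last inequality, the only wall it meets is $\rho_0^\perp$. This proves (a).

For each of the three values of $r$, one has $8c+2\sqrt{6+24r}<30$. Under the hypotheses of (b), we get $A\cdot\rho-2w>\frac45m>\frac1{11}w$ for all $(\rho,w)\in\cR_X$ with $\rho\notin\Z\rho_0$. For the other pairs, $A\cdot\rho\ge7$ and $w\le3$. Finally, $A^2\ge980-128>24$.
\end{proof}

\section{The O'Grady tenfold attached to a hyperk\"ahler fourfold}\label{secog}

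\subsection{O'Grady's moduli space}\label{og}
Let $S$ be a projective K3 surface with Picard number~$1$ and set $X_0:=S^{[2]}$. Let $\bY_0$ be the moduli space of semistable sheaves on $S$ with Mukai vector $(2,0,-2)$. Taking direct sums of ideal sheaves defines a morphism $g\colon X_0\times X_0\to\bY_0$. The following facts are proved in \cite{OG,LS,Ra,PR}.

\smallskip
\noindent(O1) The morphism $g$ identifies $\Sym^2X_0$ with $\Sing(\bY_0)$. The blow up $Y_0$ of $\bY_0$ along its reduced singular locus is a hyperk\"ahler tenfold. Its exceptional locus is an irreducible divisor $\Sigma$.

\smallskip
\noindent(O2) Let $V$ be a symplectic vector space of dimension $4$ and let $\cN\subset\mathfrak{sp}(V)=\Sym^2V$ be the variety of endomorphisms with square zero. The variety $\bY_0$ is locally analytically isomorphic to $\C^4\times\cN$. We have $\Sing(\cN)=\{u^2\mid u\in V\}=V/{\pm1}$, and the blow up of $\cN$ along this locus is the total space of $\Sym^2\cU$, where $\cU$ is the tautological rank-$2$ bundle on the Lagrangian Grassmannian $\LG(V)$.

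\smallskip
\noindent(O3) In the lattice $H^2(Y_0,\Z)$, the class $\Sigma$ has square $-6$ and divisibility $3$, and its orthogonal is $H^2(\bY_0,\Z)$. There is an isometry $H^2(\bY_0,\Z)\simeq H^2(X_0,\Z)$ under which $g^*\alpha=\alpha_1+\alpha_2$.

\smallskip
Here and below, $\alpha_i$ is the pullback of $\alpha$ from the $i$th factor of a product. In (O3), both lattices are identified with $(1,0,-1)^\perp$ by the Mukai--Donaldson homomorphism, and the formula for $g^*$ expresses that this homomorphism is additive on direct sums.

\subsection{K\"ahler cones and deformations}
We will use the next two theorems. The first one is the description of the K\"ahler cone in \cite{MO}; a primitive class of divisibility $3$ has square congruent to $-6$ modulo $18$, which explains the values below.

\begin{theo}[Mongardi--Onorati]\label{thmo}
Let $Y$ be a hyperk\"ahler deformation of $Y_0$. The K\"ahler cone of $Y$ is one of the chambers cut out in the positive cone by the hyperplanes $D^\perp$, where $D\in\Pic(Y)$ is primitive and either $D^2\in\{-2,-4\}$, or $D$ has divisibility $3$ and $D^2\in\{-6,-24\}$.
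\end{theo}

The second one is \cite[Theorem~1.3(1) and (2)]{BL}, applied to $\bY_0$.

\begin{theo}[Bakker--Lehn]\label{thbl}
The period map is surjective on each connected component of the moduli space of marked locally trivial deformations of $\bY_0$. Let $\bY$ be such a deformation, with symplectic resolution $Y$. Taking K\"ahler cones is a bijection from the fiber of the period map through $\bY$ to the set of cones obtained by restricting the chambers of $Y$ to $H^{1,1}(\bY,\R)$.
\end{theo}

We deduce that every fourfold appears in the singular locus of a deformation of $\bY_0$. The behavior of the deepest stratum under locally trivial deformations was also used in \cite{OPR}, to compute monodromy groups.

\begin{prop}\label{exist}
Let $X$ be a projective hyperk\"ahler fourfold of $\KK$-type. For a dense set of rational ample classes $A$ on $X$, there are a projective locally trivial deformation $\bY$ of $\bY_0$ and a morphism $g\colon X\times X\to\bY$ such that {\rm(O1)--(O3)} hold for $(X,\bY,g)$, the isometry in {\rm(O3)} is a Hodge isometry, and $A$ is ample on $\bY$.
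\end{prop}

\begin{proof}
By Theorem~\ref{thbl}, some locally trivial deformation of $\bY_0$ has its second cohomology Hodge isometric to $H^2(X,\Z)$. We choose the sign of the isometry so that the positive cones match. The walls of its resolution other than $\Sigma^\perp$ induce a locally finite set of hyperplanes in the positive cone of $\Pic(X)\otimes\R$. Let $A$ be a rational ample class outside these hyperplanes. By Theorem~\ref{thbl} again, there is a locally trivial deformation $\bY$ with the same period on which $A$ is K\"ahler, hence ample.

In a locally trivial family, the singular loci and their blow ups form locally trivial families, and all of these are topologically trivial over a small ball, compatibly with the strata. The smooth locus of $\Sing(\bY)$ therefore has fundamental group $\Z/2\Z$. Its universal cover extends to a finite morphism $g\colon W\to\Sing(\bY)$, locally modelled on $\C^4\times V\to\C^4\times V/{\pm1}$. The smooth projective variety $W$, with its involution, is a deformation of $X_0\times X_0$ with the exchange of the factors.

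Since $W$ is simply connected and $c_1(W)=0$, it is a product of hyperk\"ahler and Calabi--Yau manifolds, which are permuted by its automorphisms (\cite{Be}). The form $\alpha\mapsto\int_W\alpha^8$ is a multiple of $q_1^2q_2^2$, where $q_1$ and $q_2$ are non-proportional irreducible quadratic forms exchanged by the involution. This form is not a fourth power, so $W$ is not hyperk\"ahler. The morphism of Hodge structures $g^*\colon H^2(\bY,\Q)\to H^2(W,\Q)$ is injective, so $h^{2,0}(W)\ne0$ and $W$ is not Calabi--Yau. Distinct factors of $W$ contribute coprime non-constant factors to $q_1^2q_2^2$. Hence there are exactly two factors, and the involution exchanges them.

We may thus write $W=X'\times X'$ with the standard involution. The fixed locus $X'$ is a projective deformation of $X_0$, and (O1)--(O3) hold for $(X',\bY,g)$ by deformation. The isometry $H^2(\bY,\Z)\simeq H^2(X',\Z)$ is restriction to $X'\times\{\mathrm{pt}\}$, so it is a Hodge isometry. It takes $A$ to an ample class because $g$ is finite. By the Torelli theorem for $\KK$-type (see \cite[Section~3.3]{DM}), the resulting Hodge isometry $H^2(X,\Z)\simeq H^2(X',\Z)$ is induced by an isomorphism $X'\simeq X$.
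\end{proof}

\section{Nef classes on the blow up of the diagonal}\label{secnef}

Let $X$ be a projective hyperk\"ahler fourfold of $\KK$-type. We let $\tW\to X\times X$ be the blow up of the diagonal and $E$ its exceptional divisor, so that $K_{\tW}=3E$.

\begin{theo}\label{nef}
Let $A\in\Pic(X)\otimes\R$ be ample. The class $A_1+A_2-2tE$ on $\tW$ is ample when $0<t<\tau(A)$, and it is nef and big when $0\le t\le\tau(A)$.
\end{theo}

\begin{rema}\label{sharp}
The proof also shows that this class has negative top self-intersection when $t^2=\frac3{16}A^2$. When $X$ has Picard number $1$ and its degree tends to infinity, $\tau(A)^2/A^2$ tends to $\frac16$ by Lemma~\ref{num}(b). The ratio of $\tau(A)$ to the actual nef threshold is then asymptotically at least $\sqrt{8/9}>0.94$.
\end{rema}

\begin{proof}[Proof of Theorem~\ref{nef}]
We first prove nefness. Since $\tau$ is continuous, we may assume that $A$ is as in Proposition~\ref{exist} and that $0<t<\tau(A)$. Let $Y\to\bY$ be the blow up of the singular locus, with exceptional divisor $\Sigma$.

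\smallskip
{\bf Step 1. The class $A-t\Sigma$ is ample on $Y$.} The class $A-s\Sigma$ is ample for small $s>0$, and its square $A^2-6s^2$ is positive for $s\le t$. If the claim fails, there is $s\in(0,t]$ such that $A-s\Sigma$ is orthogonal to a class $D$ as in Theorem~\ref{thmo}. By (O3), we can write
$$D=\alpha-\tfrac b2\Sigma\ ,\qquad\alpha\in N_1(X),\quad b\in\Z,$$
and we may assume $b\ge0$. Then $A\cdot\alpha=3sb$ and $D^2=\alpha^2-\frac32b^2$. We have $b>0$, since otherwise $D$ would be orthogonal to an ample class.

If $D^2\in\{-2,-4\}$, set $(\rho,w):=(\alpha,3b)$; then $w^2-6\rho^2=-6D^2\in\{12,24\}$. If $D$ has divisibility $3$, the class $\rho:=\alpha/3$ is in $N_1(X)$ and we set $w:=b$; then $w^2-6\rho^2=-\frac23D^2\in\{4,16\}$. In both cases, $(\rho,w)\in\cR_X$ and $s=A\cdot\rho/w\ge\tau(A)$, a contradiction.

\smallskip
{\bf Step 2. A $\P^1$-fibration over $\tW$.} Let $\hS\subset\Sigma\times\tW$ be the closure of the fiber product of $\Sigma$ and $\tW\smallsetminus E$ over $\Sing(\bY)$, with projections
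$$\nu\colon\hS\longrightarrow\Sigma\qquad\text{and}\qquad p\colon\hS\longrightarrow\tW .$$
We describe them in the model (O2), leaving out the factor $\C^4$. There, $\tW$ is the variety of pairs $(u,\ell)$, where $\ell\subset V$ is a line and $u\in\ell$, and
$$\Sigma=\{(u^2,U)\mid u\in U,\ U\in\LG(V)\}=\cU/{\pm1}\ ,\qquad\hS=\{(u,\ell,U)\mid u\in\ell\subset U\}.$$
Hence $\hS$ is smooth and $p$ is a smooth morphism with fibers $\P(\ell^\perp/\ell)\simeq\P^1$. The morphism $\hS\to\cU$ is the blow up of the zero section, which has codimension $2$, and its exceptional divisor is $p^*E$. The quotient $\cU\to\Sigma$ is \'etale in codimension $1$. Since $K_Y=0$, adjunction gives $K_{\hS}=\nu^*(\Sigma|_\Sigma)+p^*E$. On the other hand, $K_{\hS}=K_p+3p^*E$, where $K_p$ is the relative canonical class. Therefore $\nu^*(\Sigma|_\Sigma)=K_p+2p^*E$ and, by (O3),
\begin{equation}\label{pull}
\nu^*\bigl((A-t\Sigma)|_\Sigma\bigr)=p^*(A_1+A_2-2tE)-tK_p .
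\end{equation}

\smallskip
{\bf Step 3. Descent to $\tW$.} Let $C\to\tW$ be a morphism from a smooth projective curve and let $d$ be the degree of $A_1+A_2-2tE$ on $C$. On the ruled surface $C\times_{\tW}\hS$, the class $K_p$ has square $0$ and degree $-2$ on the fibers. The class~\eqref{pull} thus has square $4td$ on this surface. It is nef by Step~1, so $d\ge0$.

This proves nefness for $0\le t\le\tau(A)$. Ampleness for $0<t<\tau(A)$ follows by convexity, since the class is ample for small $t>0$.

\smallskip
{\bf Step 4. Bigness.} Set $q:=A^2$, $s:=2t$, and $y:=s^2/q$. The normal bundle of the diagonal is $T_X$, with Segre class $1-c_2+(c_2^2-c_4)$. We have $\int_XA^4=3q^2$, $\int_XA^2c_2=30q$, $\int_Xc_2^2=828$, and $\int_Xc_4=324$, so
\begin{align*}
\int_{\tW}(A_1+A_2-sE)^8&=70(3q^2)^2-70\cdot16\cdot3q^2s^4+28\cdot4\cdot30qs^6-504s^8\\
&=42q^4\bigl(15-80y^2(1-y)-12y^4\bigr).
\end{align*}
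When $t\le\tau(A)$, we have $y\le\frac23$, and the last factor is at least $15-\frac{320}{27}-\frac{64}{27}>0$. It is negative for $y=\frac34$, as claimed in Remark~\ref{sharp}.
\end{proof}

\begin{coro}\label{sesh}
Let $L$ be an ample line bundle on $X$. At every point $x\in X$, the Seshadri constant satisfies $\varepsilon(L,x)\ge2\tau(L)$. Moreover, the twisted cotangent bundle $\Omega_X\langle L/\tau(L)\rangle$ is nef.
\end{coro}

\begin{proof}
Restrict $L_1+L_2-2\tau(L)E$ to the fiber of $\tW\to X$ over $x$, which is the blow up of $X$ at $x$, and to the divisor $E$.
\end{proof}

The positivity of twists of $\Omega_X$ by K\"ahler classes was studied by Anella and H\"oring, notably when $X$ is a very general non-projective deformation (\cite{AnH}).

\section{Projective normality and syzygies}\label{secsyz}

An ample line bundle has property $N_0$ if its ring of sections is generated in degree $1$. It is then very ample and the embedding is projectively normal. It has property $N_p$ if moreover the first $p$ steps of the minimal resolution of the ideal of $X$ consist of quadrics and linear syzygies.

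\begin{theo}\label{np}
Let $L$ be an ample line bundle on a hyperk\"ahler fourfold $X$ of $\KK$-type and let $p\ge0$. If $\tau(L)\ge2(p+1)$, then $L$ has property $N_p$.
\end{theo}

\begin{proof}
By Theorem~\ref{nef}, the class $P:=\frac1{p+1}(L_1+L_2)-4E$ is nef and big. For $m\ge1$, the Kawamata--Viehweg theorem gives $H^1(\tW,mL_1+L_2-E)=0$. The multiplication map $H^0(X,mL)\otimes H^0(X,L)\to H^0(X,(m+1)L)$ is therefore surjective, which is property $N_0$.

Let $M_L$ be the kernel of the evaluation map $H^0(X,L)\otimes\cO_X\to L$. Since $L$ is globally generated and has no higher cohomology, $M_L$ is the derived direct image of $\cO(L_2-E)$ by the first projection $\tW\to X$. For $1\le j\le p+1$, let $\tW_j$ be the fiber product of $j$ copies of this smooth morphism. It maps to $X^{j+1}$, whose factors we number from $0$ to $j$, and its canonical class is $3(E_1+\dots+E_j)$. By the K\"unneth formula,
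$$H^1(X,M_L^{\otimes j}\otimes L^{\otimes m})=H^1\Bigl(\tW_j,\ mL_0+\sum_{i=1}^j(L_i-E_i)\Bigr).$$
The class on the right is the sum of $K_{\tW_j}$, of a nef class, and of the $j$ pullbacks of $P$. The sum of these pullbacks is nef, and it is big because $P$ is the sum of an ample and an effective class. These cohomology groups thus vanish for all $m\ge1$, and Green's criterion (see \cite[Section~1]{EL}) gives property $N_p$.
\end{proof}

Combining this with Lemma~\ref{num}(b) and (c), we obtain the following.

\begin{coro}\label{corpn}
Let $L$ be an ample line bundle on a hyperk\"ahler fourfold $X$ of $\KK$-type.

\noindent{\rm(a)} If $\Pic(X)=\Z L$ and $L^2\ge24$, then $L$ is very ample and projectively normal.

\noindent{\rm(b)} The line bundle $mL$ has property $N_p$ for all $m\ge8(p+1)$. It has property $N_p$ for all $m\ge6(p+1)$ if no isotropic divisor class has product $1$ with $L$.
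\end{coro}

\section{The locus where the polarization is not very ample}\label{secmain}

Let $\cV_{2n}^{(\gamma)}\subset\cM_{2n}^{(\gamma)}$ be the closed subset of pairs $(X,L)$ for which $L$ is not very ample. For $k>0$, let $\cH_k\subset\cM_{2n}^{(\gamma)}$ be the set of pairs for which some primitive isotropic $F\in\Pic(X)$ satisfies $L\cdot F=k$. It is a finite, possibly empty, union of Heegner divisors (we use this name also for their inverse images by the period map; see \cite[Section~4]{DM}).

\begin{theo}\label{main}
{\rm(a)} Assume $2n\ge32$ and let $(X,L)\in\cM_{2n}^{(\gamma)}$. Then $L$ is very ample and projectively normal, unless there is $\rho\in N_1(X)$ with $L\cdot\rho>0$ and
\begin{itemize}
\item $\rho^2=-2$ and $L\cdot\rho\le3$; or
\item $\rho^2\in\{-\frac12,-\frac52\}$ and $L\cdot\rho\le5$; or
\item $\rho^2=0$ and $L\cdot\rho\le7$; or
\item $\rho^2=\frac32$ and $L\cdot\rho\le9$; or
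\item $\rho^2=2$ and $L\cdot\rho\le11$.
\end{itemize}
These conditions define finitely many Heegner divisors, and the last two cannot hold when $2n>60$.

\noindent{\rm(b)} Assume $2n\ge2000$. Then
$$\cV_{2n}^{(\gamma)}=\cH_1\cup\cH_2\cup\cW ,$$
where $\cW$ is closed of codimension at least $2$ in $\cM_{2n}^{(\gamma)}$.
\end{theo}

\begin{rema}
The loci $\cH_1$ and $\cH_2$ are the analogues of the loci of unigonal and hyperelliptic K3 surfaces; the first one is empty when $\gamma=2$. The proof shows that a point of $\cW$ either has Picard number at least $3$, or lies on $\cH_k$ for some $k\le7$.
\end{rema}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion in (a) follows from Lemma~\ref{num}(a) and Theorem~\ref{np}. A class $\rho$ in the list is not proportional to $L$, since that would give $L\cdot\rho\ge n\ge16$. Its projection to $L^\perp$ has one of finitely many squares, so we obtain finitely many Heegner divisors. The last assertion is the Hodge index theorem.

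We now assume $2n\ge2000$. We say that $L$ \emph{separates} a subscheme $Z\subset X$ of length $2$ if $H^0(X,L)\to H^0(Z,L)$ is surjective.

Let $(X,L)\in\cH_k$, with $k\le7$. By Lemma~\ref{iso}, the class $F$ is nef. By \cite[Remark~5.2(d)]{DM}, the fourfold $X$ is then a moduli space of one-dimensional sheaves on a twisted K3 surface $(S,\alpha)$ of degree $2$, and the support morphism $f\colon X\to\P^2$ is a Lagrangian fibration with $F=f^*\cO(1)$. On a smooth fiber, $L$ has self-intersection $\int_XL^2F^2=2k^2$, hence $k^2$ independent sections. An abelian surface does not embed in $\P^3$, so $\cH_1\cup\cH_2\subset\cV_{2n}^{(\gamma)}$.

It remains to show that $L$ is very ample at a very general point $(X,L)$ of each Heegner divisor in (a) that is not contained in $\cH_1\cup\cH_2$. Such an $X$ has Picard number $2$. We may take the class $\rho$ primitive in $N_1(X)$, and we set $k:=L\cdot\rho$.

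\medskip
{\bf Case $\rho^2=0$.} We have $3\le k\le7$, and we keep the notation above with $F=\rho$. The rational transcendental Hodge structures of $S$ and $X$ are isometric, so $S$ is a very general double plane. The inverse image $C\subset S$ of any line is therefore an integral curve with at worst ordinary nodes and cusps. The class $\alpha$ is trivial on $C$, and the corresponding fiber of $f$ is the compactified Jacobian of $C$.

The line bundle $L$ is the determinant line bundle attached to a class $u$ in the Grothendieck group of twisted sheaves on $S$, and $F$ is attached, up to sign, to the class of a point (\cite{Yo}). Since this correspondence is an isometry, we may take $u$ of rank $k$. On the fiber, $L$ is then $\det R\Gamma(C,I\otimes u|_C)^{-1}$, where $I$ runs through the compactified Jacobian and $\chi(I\otimes u|_C)=0$. This last equality shows that the degree of $u|_C$ is divisible by $k$. Since $K^0(C)=\Z\oplus\Pic(C)$ and $\Pic^0(C)$ is divisible, $u|_C$ is $k$ times the class of a line bundle. After translation by this line bundle, $L$ becomes $k$ times the theta divisor. By \cite[Theorem~7]{Es}, this multiple is very ample for $k\ge3$ on the compactified Jacobian of an integral curve with only ordinary nodes and cusps.

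The morphism $f$ is flat and $R^if_*L=0$ for $i>0$. The sheaf $f_*L$ is thus locally free and commutes with base change, and $X$ embeds in the associated projective bundle. By Lemma~\ref{iso}, the classes $L-2F$ and $L-3F$ are ample, so
$$H^1(\P^2,f_*L(-2))=H^2(\P^2,f_*L(-3))=0 .$$
Hence $f_*L(-1)$ is $0$-regular, so it is globally generated, and $L$ is very ample.

\medskip
In the two remaining cases, we use the notation of Lemma~\ref{wall}, with $\rho_0=\rho$. The class $N$ is nef and big, and it defines an extremal contraction of $X$.

\medskip
{\bf Case $\rho^2\in\{-\frac12,-2\}$.} The contraction is divisorial. Its exceptional divisor $D$ is a smooth $\P^1$-fibration $\pi\colon D\to S$ over a K3 surface, with fibers of class $\rho$ (\cite{HT,vGK}). In particular, $D\cdot\rho=-2$ and $D=-2\eta$.

\emph{We claim that $L|_D$ and $(L-D)|_D$ are very ample.} The symplectic form does not vanish on $D$, so the transcendental Hodge structure of $X$, which is irreducible of rank $21$, embeds in $H^2(S,\Q)$. Thus $S$ has Picard number $1$. Write $N|_D=\pi^*N_S$. The Fujiki relation gives
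$$-2\int_SN_S^2=\int_XN^2D^2=(N\cdot N)(D\cdot D),$$
hence $\int_SN_S^2\ge2000$. An integral curve on $S$ with a point of multiplicity $m$ has self-intersection at least $\max\{2,m(m-1)-2\}\ge\frac49m^2$. As its class is proportional to $N_S$, all Seshadri constants of $\frac12N_S$ are at least $\frac13\sqrt{2000}>4$.

Let $M$ be $L$ or $L-D$, so that $M=N+a\eta$ with $1\le a\le7$. We have
$$M|_D-K_D=\tfrac12\pi^*N_S+\bigl(\tfrac12N+(a+2)\eta\bigr)\big|_D ,$$
and the second term is ample by Lemma~\ref{wall}(a). Blow up $S$ at two distinct points $x$ and $y$, or at one point $x$, with exceptional curves $e_x$ and $e_y$. The class $\frac12N_S-2e_x-2e_y$, respectively $\frac12N_S-3e_x$, is nef. The Kawamata--Viehweg theorem on the pullback of $D$ gives
$$H^1(D,M\otimes\pi^*(\mathfrak m_x\mathfrak m_y))=0\qquad\text{for all }x,y\in S,\text{ distinct or not}.$$
Every subscheme of length $2$ of $D$ lies over the finite scheme defined by some ideal $\mathfrak m_x\mathfrak m_y$, and $M|_D$ is $\pi$-very ample because $a\ge1$. This proves the claim.

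By Lemma~\ref{wall}(a), the classes $L-D$ and $L-2D$ are ample, so all sections of $L|_D$ and of $(L-D)|_D$ extend to $X$. Hence $L$ has no base points on $D$ and separates all subschemes of length $2$ contained in $D$. It also separates tangent vectors transverse to $D$: multiply an equation of $D$ by a section of $L-D$ that does not vanish at the point.

Finally, choose $j\ge1$ with $k+2j\in\{7,8\}$. By Lemma~\ref{wall}(b) and Theorem~\ref{np}, the line bundle $L-jD=N+(k+2j)\eta$ is very ample. Its sections, viewed as sections of $L$, vanish on $D$ and separate all subschemes of length $2$ of $X\smallsetminus D$. So $L$ separates these subschemes, as well as any pair of points of which exactly one is on $D$. Thus $L$ is very ample.

\medskip
{\bf Case $\rho^2=-\frac52$.} The contraction is small. Its exceptional locus $\Pi$ is a disjoint union of Lagrangian planes whose lines have class $\rho$, and the adjacent chamber is the ample cone of the Mukai flop $X'$ of $X$ along $\Pi$ (\cite{WW,HT}, \cite[Remark~5.2(b)]{DM}). Let $\mu\colon\widehat X\to X$ be the blow up of $\Pi$. Its exceptional divisor $G$ is a canonical divisor. Write
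$$L=A+B\ ,\qquad A:=\tfrac7{10}N+8\eta\ ,\qquad B:=\tfrac3{10}N-b\eta\ ,\qquad b:=8-k\in\{3,\dots,7\}.$$
By Lemma~\ref{wall}, the class $A$ is ample with $\tau(A)>2$, and $B$ is ample on $X'$. The pullback of $B$ by $\widehat X\to X'$ is $\mu^*B-bG$, which is therefore semiample.

\emph{Subschemes supported on $\Pi$.} The class $\mu^*L-bG$ is nef and big, hence so is $\mu^*L-3G$. The Kawamata--Viehweg theorem gives $H^1(X,L\otimes\cI_\Pi^2)=0$. On each plane, we have $L|_{\P^2}=\cO(k)$ and $L\otimes\cI_\Pi/\cI_\Pi^2=T_{\P^2}(k)$, and the latter is globally generated with $H^1=0$. It follows that $L$ has no base points on $\Pi$ and separates all subschemes of length $2$ supported on $\Pi$.

\emph{Other subschemes.} Set $Q:=H^0(X,2L\otimes\cI_\Pi^{2b-1})$. By Theorem~\ref{nef}, all Seshadri constants of $2A$ exceed $8$. Blow up $\widehat X$ at two distinct points $x,y\notin G$, or at one such point. Then $2\mu^*A-4E_x-4E_y$, respectively $2\mu^*A-5E_x$, is nef and big. Adding $2(\mu^*B-bG)$ and the canonical class, we obtain
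$$H^1(X,2L\otimes\cI_\Pi^{2b-1}\mathfrak m_x\mathfrak m_y)=0\qquad\text{for all }x,y\notin\Pi,\text{ distinct or not}.$$
So $Q$ surjects onto $H^0(Z,2L)$ for every subscheme $Z\subset X\smallsetminus\Pi$ of length $2$.

We next show that $Q$ is contained in the image of $H^0(X,L)^{\otimes2}$. For $m$ large and divisible, let $B_0$ be the image in $X$ of a general member of $|m(\mu^*B-bG)|$, divided by $m$. This effective $\Q$-divisor has class $B$, and its multiplier ideal satisfies
$$\cJ(X,2B_0)=\mu_*\cO((1-2b)G)=\cI_\Pi^{2b-1}.$$
Let $\Delta$ be the sum of the two pullbacks of $B_0$ to $\tW$. It does not contain $E$, and
$$L_1+L_2-(K_{\tW}+E+\Delta)\equiv A_1+A_2-4E$$
is ample by Theorem~\ref{nef}. The Kawamata--Viehweg theorem on a log resolution of $E+\Delta$ then shows, as in the proof of the restriction theorem \cite[Theorem~9.5.1]{La}, that every section of $(L_1+L_2)|_E\otimes\cJ(E,\Delta|_E)$ extends to a section of $L_1+L_2$ on $\tW$. The divisor $\Delta|_E$ is the pullback of $2B_0$ by the smooth morphism $E\to X$, so $\cJ(E,\Delta|_E)$ is the pullback of $\cI_\Pi^{2b-1}$. This proves the inclusion.

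Let $Z$ be a subscheme of length $2$ which is not supported on $\Pi$. The map $H^0(X,L)^{\otimes2}\to H^0(Z,2L)$ is surjective. We just proved this when $Z$ misses $\Pi$. When $Z=\{x,y\}$ with $x\in\Pi$, some element of $Q$ vanishes at $x$ but not at $y$, and some section of $L$ does not vanish at $x$. The image of $H^0(X,L)$ in $H^0(Z,L)$ therefore has dimension $2$, and $L$ is very ample.
\end{proof}

\begin{exam}[Trigonal K3 surfaces: a component of codimension $2$]\label{trig}
Assume $2n\ge2000$. Let $S$ be a K3 surface whose Picard lattice has a basis $(H,C)$ with $H$ ample and
$$H^2=2n+2\ ,\qquad H\cdot C=3\ ,\qquad C^2=0 .$$
These surfaces depend on $18$ parameters. A class of square $-2$ on $S$ has degree $\pm n$, and a non-zero isotropic class has degree at least $3$ in absolute value. By \cite{SD}, the class $H$ embeds $S$ as a surface without lines, and $|C|$ is a pencil of plane cubics.

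Sending a subscheme of length $2$ to the line it spans defines a finite morphism from $S^{[2]}$ to a Grassmannian. It is given by the complete linear system of the polarization $L:=H-\delta$, where $2\delta$ is the class of the divisor of non-reduced subschemes. This polarization has degree $2n$ and divisibility $1$. It is not very ample, because $S$ has trisecant lines.

Two non-proportional isotropic classes $F$ and $F'$ with positive degrees satisfy $L^2\le2(L\cdot F)(L\cdot F')$ by the Hodge index theorem. Since $L\cdot C=3$, the pair $(S^{[2]},L)$ is on neither $\cH_1$ nor $\cH_2$. By Theorem~\ref{main}(b), these pairs are Zariski dense in a union of components of $\cV_{2n}^{(1)}$ of codimension exactly $2$.
\end{exam}

\begin{thebibliography}{OPR}

\bibitem[AH]{AH} D.~Agostini, A.~H\"oring, Fixed divisors on hyperk\"ahler manifolds, arXiv:2511.11226.

\bibitem[AnH]{AnH} F.~Anella, A.~H\"oring, Twisted cotangent bundle of hyperk\"ahler manifolds, \emph{J. \'Ec. polytech. Math.} {\bf8} (2021).

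\bibitem[BL]{BL} B.~Bakker, C.~Lehn, A global Torelli theorem for singular symplectic varieties, \emph{J. Eur. Math. Soc.} {\bf23} (2021), arXiv:1612.07894.

\bibitem[B]{Be} A.~Beauville, Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle, \emph{J. Differential Geom.} {\bf18} (1983).

\bibitem[CG]{CG} F.~Catanese, L.~G\"ottsche, $d$-very-ample line bundles and embeddings of Hilbert schemes of $0$-cycles, \emph{Manuscripta Math.} {\bf68} (1990).

\bibitem[D]{De} O.~Debarre, Hyper-K\"ahler manifolds, \emph{Milan J. Math.} {\bf90} (2022).

\bibitem[DM]{DM} O.~Debarre, E.~Macr\`i, On the period map for polarized hyperk\"ahler fourfolds, arXiv:1704.01439.

\bibitem[EL]{EL} L.~Ein, R.~Lazarsfeld, Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension, \emph{Invent. Math.} {\bf111} (1993).

\bibitem[E]{Es} E.~Esteves, Very ampleness for Theta on the compactified Jacobian, \emph{Math. Z.} {\bf226} (1997), arXiv:alg-geom/9709005.

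\bibitem[vGK]{vGK} B.~van Geemen, G.~Kapustka, Contractions of hyper-K\"ahler fourfolds and the Brauer group, arXiv:2105.07697.

\bibitem[GO]{GO} F.~Gounelas, J.~C.~Ottem, Remarks on the positivity of the cotangent bundle of a K3 surface, \emph{\'Epijournal G\'eom. Alg\'ebrique} {\bf4} (2020).

\bibitem[HT]{HT} B.~Hassett, Yu.~Tschinkel, Moving and ample cones of holomorphic symplectic fourfolds, \emph{Geom. Funct. Anal.} {\bf19} (2009).

\bibitem[HwT]{HwT} J.-M.~Hwang, W.-K.~To, Buser--Sarnak invariant and projective normality of abelian varieties, in \emph{Complex and differential geometry}, Springer, 2011.

\bibitem[K]{Kn} A.~L.~Knutsen, On $k$th-order embeddings of K3 surfaces and Enriques surfaces, \emph{Manuscripta Math.} {\bf104} (2001).

\bibitem[L]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LPP]{LPP} R.~Lazarsfeld, G.~Pareschi, M.~Popa, Local positivity, multiplier ideals, and syzygies of abelian varieties, \emph{Algebra Number Theory} {\bf5} (2011).

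\bibitem[LS]{LS} M.~Lehn, C.~Sorger, La singularit\'e de O'Grady, \emph{J. Algebraic Geom.} {\bf15} (2006).

\bibitem[MO]{MO} G.~Mongardi, C.~Onorati, Birational geometry of irreducible holomorphic symplectic tenfolds of O'Grady type, \emph{Math. Z.} {\bf300} (2022), arXiv:2010.12511.

\bibitem[O]{OG} K.~O'Grady, Desingularized moduli spaces of sheaves on a K3, \emph{J. Reine Angew. Math.} {\bf512} (1999).

\bibitem[OPR]{OPR} C.~Onorati, A.~Perego, A.~Rapagnetta, Locally trivial monodromy of moduli spaces of sheaves on K3 surfaces, \emph{Trans. Amer. Math. Soc.} {\bf377} (2024).

\bibitem[PR]{PR} A.~Perego, A.~Rapagnetta, Deformation of the O'Grady moduli spaces, \emph{J. Reine Angew. Math.} {\bf678} (2013).

\bibitem[P]{Pi} A.~Pilastro, On Fujita's conjecture for a general hyperk\"ahler manifold in the standard series of examples, arXiv:2602.12439.

\bibitem[Ra]{Ra} A.~Rapagnetta, On the Beauville form of the known irreducible symplectic varieties, \emph{Math. Ann.} {\bf340} (2008).

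\bibitem[Ri]{Ri} U.~Rie\ss, Base divisors of big and nef line bundles on irreducible symplectic varieties, arXiv:1807.05192.

\bibitem[SD]{SD} B.~Saint-Donat, Projective models of K3 surfaces, \emph{Amer. J. Math.} {\bf96} (1974).

\bibitem[WW]{WW} J.~Wierzba, J.~Wi\'sniewski, Small contractions of symplectic $4$-folds, \emph{Duke Math. J.} {\bf120} (2003).

\bibitem[Y]{Yo} K.~Yoshioka, Moduli spaces of twisted sheaves on a projective variety, in \emph{Moduli spaces and arithmetic geometry}, Adv. Stud. Pure Math. {\bf45}, 2006.

\end{thebibliography}
\end{document}
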